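\documentclass{article}
\usepackage[totalwidth=13.0cm,totalheight=20.0cm]{geometry}
\usepackage{latexsym,amsthm,amsmath,amssymb,url}

\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}
\newtheorem{krule}{Reduction Rule}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\spn}[1]{\langle #1\rangle}

\begin{document}

\title{Systems of Linear Equations over $\mathbb{F}_2$ with Small Excess and a Subexponential Idempotent Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The excess of an assignment for a weighted system of linear equations over $\F$ is the weight it satisfies minus the weight it falsifies. Which systems with integral weights have small maximum excess? This question is a case of the quantitative idempotent problem, which asks for the structure of integer-valued functions of small spectral norm.

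We prove that every integer-valued function on $\F^n$ of spectral norm at most $M$ is a signed sum of $2^{O(\sqrt M\log^4M)}$ indicator functions of subspaces. Green and Sanders (GAFA 18, 2008) obtained a doubly exponential bound, and Sanders (arXiv:1804.04050) improved it to $\exp(M^{3+o(1)})$. Our bound is subexponential in $M$, which is impossible in cyclic groups.

It follows that every system of maximum excess at most $k$ is equivalent to a union of $2^{O(\sqrt k\log^4k)}$ systems, in each of which the equations form an affine subspace. For bounded weights and distinct left-hand sides, a quasi-polynomial number suffices.

We also show that a subset of $\F^n$ whose density is within $\varepsilon$ of $1/3$ has spectral norm at least $(\log(1/\varepsilon))^{1-o(1)}$. This proves a conjecture of Sanders (Bull. London Math. Soc. 39, 2007) for $\F^n$ up to a power of $\log\log(1/\varepsilon)$.
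\end{abstract}

\section{Introduction}\label{sec:intro}

An instance of \textsc{Max Lin} is a system $Az=b$ of $m$ linear equations over $\F$ in $n$ variables, with a positive weight on each equation. All our weights are integers. The {\em excess} of an assignment is the weight of the equations it satisfies minus the weight of the others. A random assignment has expected excess $0$, and Mahajan et al. \cite{MRS} asked how hard it is to decide whether excess $k$ can be reached.

Crowston, Gutin, Jones, Kim and Ruzsa \cite{CGJKR} proved that it can be reached whenever $A$ has rank $n$ and distinct rows and $2\le k\le m\le 2^{n/(k-1)}-2$. Their theorem was later used to show that the problem is fixed-parameter tractable \cite{CFG}. It says that a system of small maximum excess has many equations compared with its rank, but it does not describe these equations. In the extremal examples of \cite{CGJKR}, the left-hand sides are the nonzero vectors of one or two subspaces. We study how many subspaces are needed in general.

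This is best done in the language of Fourier analysis. Let $\chi_x(s)=(-1)^{x\cdot s}$. A function $\phi:\F^n\to\mathbb{C}$ has a unique expansion $\phi=\sum_x\hat\phi(x)\chi_x$, and its {\em spectral norm} is
$$\|\phi\|=\sum_x|\hat\phi(x)|.$$
A system of maximum excess at most $k$ is encoded by an integer-valued function of spectral norm $k$ (Proposition \ref{prop:lin}). A {\em block} is a function $\pm\chi_x1_B$, where $B$ is a nonempty affine subspace. Every block has spectral norm 1 and is a signed sum of at most four indicator functions of linear subspaces. For integer-valued $\phi$, let $L(\phi)$ be the least number of blocks with sum $\phi$. Clearly $\|\phi\|\le L(\phi)$.

A bound in the other direction is a quantitative form of Cohen's idempotent theorem \cite{Cohen}. Suppose that $\|\phi\|\le M$. For $\{0,1\}$-valued $\phi$, Green and Sanders \cite{GS} proved that $L(\phi)\le 2^{2^{O(M^4)}}$, and Shpilka, Tal and Volk \cite{STV} proved the dimension-dependent bound $2^{O(M^2+M\log n)}$. The best published dimension-free bound that we know of is $\exp(M^{3+o(1)})$, due to Sanders \cite{San19}. From below, a sum of independent point masses shows that $\Omega(M^2)$ blocks may be needed (cf. \cite{San19}). In cyclic groups the analogous quantity is at least exponential: for a prime $q$, an interval of length $\lfloor q/2\rfloor$ in $\Z/q\Z$ has spectral norm $O(\log q)$ and is not a signed sum of $o(q)$ indicator functions of cosets.

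In Section \ref{sec:norm} we prove our main result, which shows that $\F^n$ behaves differently: {\em if $\phi:\F^n\to\Z$ and $\|\phi\|\le M$, where $M\ge2$, then}
$$L(\phi)\le 2^{O(\sqrt M\log^4M)}.$$
We do not settle whether a polynomial bound holds.

Section \ref{sec:cor} contains the applications. A system of maximum excess at most $k$ decomposes into $2^{O(\sqrt k\log^4k)}$ blocks. If its left-hand sides are distinct and its weights are at most $w$, it decomposes into $2^{O(w\log^7k)}$ blocks. When all weights and right-hand sides equal 1, this is the setting of Chowla's cosine problem in $\F^n$, where approximate descriptions by subgroups were given by Sanders \cite{San10} and by Jin et al. \cite{JMTZ}. Our descriptions are exact. We also consider sets $X\subseteq\F^n$ of density within $\varepsilon$ of $1/3$. Sanders \cite{San07} proved that $\|1_X\|=\Omega(\log\log(1/\varepsilon))$ and conjectured the optimal bound $\Omega(\log(1/\varepsilon))$. We prove the conjectured bound up to a factor $(\log\log(1/\varepsilon))^7$.

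The proof alternates between two operations. The first adds or subtracts two halves of $\phi$ and lowers its norm substantially. For systems of equations it is the elimination step of Algorithm $\cal H$ of \cite{CGJKR}, and related norm-reducing restrictions appear in \cite{STV,TWXZ}. When the first operation is unavailable, we split off the rounded average of $\phi$ over a subspace. Splitting by averaging is the strategy of \cite{GS,San19}, where it leads to functions that are only approximately integer-valued. We show that the average is close to its rounding {\em in spectral norm}, and so all our functions remain exactly integer-valued.

To find the subspace, we start from the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao \cite{GGMT} and then study linear dependencies in a random list of Fourier characters. Several ideas here are borrowed. The random list resembles the random current representation of the Ising model \cite{Aiz}. The extremal choice of the subspace is in the spirit of spreadness arguments such as \cite{ALWZ}. Multiplying copies of a function to cancel low-order terms is the idea of Graeffe's root-squaring method, and the use of zero-free regions of generating functions goes back to Yang and Lee \cite{YL}.

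\section{Results on Spectral Norm}\label{sec:norm}

Let $G=\F^n$. In this section $M$ is an integer larger than a suitable absolute constant, $D$ is an integer with $1\le D\le M$, and
$$\ell=\lceil\log_2M\rceil,\qquad p=2D\ell^6 .$$
Thus $4p+2\le4^\ell$. Asymptotic notation refers to $M\to\infty$ and is uniform in all other parameters.

Put $Q(\phi)=\sum_s|\phi(s)|^2$. For a subspace $H$ of $G$, let
$$\phi_H(t)=\E_{s\in H}\,\phi(t+s)=\sum_{x\in H^\perp}\hat\phi(x)\chi_x(t).$$
We have $\|\phi\|=\|\phi_H\|+\|\phi-\phi_H\|$, $\max|\phi|\le\|\phi\|$ and $\|\phi\phi'\|\le\|\phi\|\,\|\phi'\|$. In particular, a nonzero integer-valued function has norm at least 1. We call $\phi$ {\em $H$-invariant} if $\phi=\phi_H$. By Cauchy--Schwarz and Parseval's identity,
\begin{equation}\label{eq:inv}
\|\phi\|^2\le Q(\phi)/|H|\quad\mbox{for $H$-invariant }\phi .
\end{equation}
If $\phi$ is $H$-invariant and integer-valued, then $L(\phi)\le Q(\phi)/|H|$, as we may use cosets of $H$ as blocks.

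Let $\phi:G\to\Z$. A {\em $D$-part} of $\phi$ is a nonzero function $\theta:G\to\Z$ such that, for some subspace $H$,
$$\theta\mbox{ is $H$-invariant},\qquad \|\theta-\phi_H\|\le M^{-2},\qquad Q(\theta)\le2^{21D\ell^7}|H| .$$
Each of the following rules replaces $\phi$ by two integer-valued functions.

\begin{krule}\label{rule:fold}
Suppose that $\sigma\sum_x|\hat\phi(x)|\chi_x(s)<-D$ for some $s\ne0$ and $\sigma\in\{-1,1\}$. Partition $G$ into affine hyperplanes $G_0$ and $G_1=G_0+s$, named so that $Q(1_{G_1}\phi)\le Q(\phi)/2$. Replace $\phi$ by
$$\alpha=1_{G_0}\cdot(\phi+\sigma\phi(\cdot+s))\quad\mbox{and}\quad\beta=1_{G_1}\phi .$$
\end{krule}

\begin{krule}\label{rule:split}
If $\phi$ has a $D$-part $\theta$, replace $\phi$ by $\theta$ and $\phi-\theta$.
\end{krule}

\begin{lemma}\label{lem:rules}
In Rule \ref{rule:fold} we have $L(\phi)\le L(\alpha)+L(\beta)$ and
$$\|\alpha\|\le\|\phi\|-D,\quad Q(\alpha)\le2Q(\phi),\quad\|\beta\|\le\|\phi\|,\quad Q(\beta)\le Q(\phi)/2 .$$
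In Rule \ref{rule:split} we have $L(\theta)\le2^{21D\ell^7}$, $Q(\phi-\theta)\le Q(\phi)$ and
$$\|\theta\|+\|\phi-\theta\|\le\|\phi\|+2M^{-2},\qquad\|\phi-\theta\|\le\|\phi\|-1/2 .$$
\end{lemma}
\begin{proof}
In Rule \ref{rule:fold}, $\|\alpha\|\le\sum_x|\hat\phi(x)|(1+\sigma\chi_x(s))\le\|\phi\|-D$, and the other three displayed bounds are immediate. Observe that $\phi=\alpha+\beta-\sigma\beta(\cdot+s)$. Write $\beta$ as a sum of $L(\beta)$ blocks. Multiplying them by $1_{G_1}$, we may assume that each is of the form $g=\pm\chi_x1_B$ with $B\subseteq G_1$. Some character is constant on $G_1$ and equals $-1$ at $s$, so we may also assume that $\chi_x(s)=-\sigma$. Then $g-\sigma g(\cdot+s)=\pm\chi_x1_{B\cup(B+s)}$ is a single block. Hence $L(\phi)\le L(\alpha)+L(\beta)$.

In Rule \ref{rule:split}, $L(\theta)\le Q(\theta)/|H|$. On each coset of $H$, the value of $\theta$ is the integer nearest to the mean of $\phi$. It therefore approximates $\phi$ in mean square at least as well as 0 does, which gives $Q(\phi-\theta)\le Q(\phi)$. The last two bounds follow from $\|\phi\|=\|\phi_H\|+\|\phi-\phi_H\|$ and $\|\theta\|\ge1$.
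\end{proof}

The next algorithm starts with a collection consisting of one unmarked function $\phi:G\to\Z$ with $\|\phi\|\le M$.

\begin{center}
\fbox{~\begin{minipage}{11cm}
\textsc{Algorithm $\cal B$}

\smallskip
Repeat as long as the collection has an unmarked nonzero function:
\begin{enumerate}
\item Pick such a function.
\item If Rule \ref{rule:fold} applies to it, apply Rule \ref{rule:fold}.
\item Otherwise apply Rule \ref{rule:split} to it and mark $\theta$.
\end{enumerate}
\smallskip
\end{minipage}~}
\end{center}

\begin{lemma}\label{lem:alg}
Suppose that $Q(\phi)\le2^{M^2/2}$ and that Step 3 can always be carried out. Then $L(\phi)\le M^{2M/D+2}\,2^{21D\ell^7}$.
\end{lemma}
\begin{proof}
View the run as a binary tree in which $\alpha$ and $\theta$ are first children and $\beta$ and $\phi-\theta$ are second children. By Lemma \ref{lem:rules}, a path from the root has at most $M/D$ steps to some $\alpha$, at most $2M$ steps to some $\phi-\theta$, at most $M^2/2+M/D+1$ steps to some $\beta$, and at most one step to some $\theta$. So its length is less than $M^2$. A leaf is determined by the positions of the steps to first children on its path. Hence there are at most $(M^2)^{M/D+1}$ leaves. Each leaf is zero or marked, and $L(\phi)$ is at most the sum of $L$ over the leaves.
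\end{proof}

Our main task is to show that Step 3 never fails. Call $\nu:\F^d\to\mathbb{R}_{\ge0}$ {\em balanced} if
$$\sum_x\nu(x)\le M\quad\mbox{and}\quad\Big|\sum_x\nu(x)\chi_x(s)\Big|\le D\mbox{ for all }s\ne0 .$$
If $\|\phi\|\le M$ and Rule \ref{rule:fold} does not apply to $\phi$, then $|\hat\phi|$ is balanced.

Suppose that $\nu$ is balanced and $d\ge10p\ell$. For a subspace $W$ of dimension at most $3p$ and $1\le j\le3p$, separating the term $s=0$ gives
\begin{equation}\label{eq:mom}
\begin{split}
\sum_{x_1+\cdots+x_j\in W}\nu(x_1)\cdots\nu(x_j)&=\E_{s\in W^\perp}\Big(\sum_x\nu(x)\chi_x(s)\Big)^j\\
&\le D^j+M^j2^{3p-d}\le2D^j .
\end{split}
\end{equation}
We will deduce from (\ref{eq:mom}) that, modulo a suitable small subspace, large connected families of vectors have little weight.

We need some terminology. A {\em list} $A$ is a finite family of vectors in which repeated vectors count as different members, and $\spn A$ is its span. A {\em circuit} is a minimal nonempty sublist with zero sum. A list is {\em cyclic} if it is a union of circuits. The {\em nullity} $\eta(A)$ is $|A|-\dim\spn A$. The zero-sum sublists form a vector space of dimension $\eta(A)$, and each is a disjoint union of circuits. Being the same member or lying in a common circuit is an equivalence relation. Its classes are the {\em components}, and a list with one component is {\em connected}. Components are connected, and the span of a list is the direct sum of the spans of its components. If a list is partitioned into two sublists whose spans meet only in 0, then every component lies in one of them. (See \cite[Chapter 4]{Oxley}.) All these notions can be taken {\em modulo} a subspace $W$, that is, in $\F^d/W$. We write $\eta_W$ for the nullity modulo $W$, so that
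\begin{equation}\label{eq:null}
\eta_W(A)-\eta(A)=\dim(\spn A\cap W).
\end{equation}
For $A=(x_1,\ldots,x_j)$ put $\nu(A)=\nu(x_1)\cdots\nu(x_j)$. For a property $\cal P$ of lists, let $N_j({\cal P})=\frac1{j!}\sum\nu(A)$, where the sum is over the ordered $j$-tuples $A$ with property $\cal P$.

\begin{theorem}\label{thm:conn}
Let $\nu$ be a balanced function on $\F^d$, where $d\ge10p\ell$. Then there is a subspace $V$ of dimension at most $p/2$ such that
$$N_j(\mbox{\rm connected modulo }V)\le\ell^{-3j}\quad\mbox{for all }\ell<j\le p .$$
\end{theorem}

\begin{proof}
Put $\lambda=\ell^{9/2}$ and $P=20\lambda D$, so that $P\le p$. Let $T$ be a random list in which the multiplicities of the vectors $x$ are independent Poisson variables with means $\lambda\nu(x)$. For any relation $R$ between lists, the Mecke formula \cite[Theorem 4.4]{LP} states that
$$\frac{\lambda^j}{j!}\sum_{A\in(\F^d)^j}\nu(A)\Pr[R(T,A)]=\E\,\big|\{A\subseteq T:\ |A|=j,\ R(T\setminus A,A)\}\big| .$$
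In particular, the expected number of sublists of $T$ of size $j$ with property $\cal P$ is $\lambda^jN_j({\cal P})$. We also obtain a {\em counting principle}. Suppose that $\Pr[R(T,A)]\ge1/2$ for every fixed $j$-tuple $A$ with property $\cal P$. Suppose also that every list $U$ has at most $q$ sublists $A$ of size $j$ that have property $\cal P$ and satisfy $R(U\setminus A,A)$. Then $\lambda^jN_j({\cal P})\le2q$.

Let $T'$ be obtained by keeping each member of $T$ independently with probability $1/8$. All of the above holds for $T'$ with $\lambda/8$ in place of $\lambda$.

\medskip\noindent{\em Cores.}
Call a circuit {\em short} if it has at most $2p$ members. Let $K_W(T)$ be the union of the short circuits of $T$ modulo $W$. A circuit modulo $W$ is a disjoint union of circuits modulo any larger subspace, so $K_W(T)$ grows with $W$. It also grows with $T$. Call $T$ {\em $W$-tame} if $|K_W(T)|\le P$.

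If $\dim W\le3p$, then $T$ is $W$-tame with probability $1-o(1)$. Indeed, if it is not, then by collecting short circuits one at a time we find a sublist that is cyclic modulo $W$ and has size in $(P,3p]$. A uniformly random zero-sum sublist of it (modulo $W$) contains each member with probability $1/2$. So $T$ has a sublist with sum in $W$ and size in $(P/2,3p]$. By (\ref{eq:mom}), the expected number of these is at most $\sum_{j>P/2}2(e\lambda D/j)^j=o(1)$.

We will repeatedly use the following observation.
\begin{quote}
$(*)$ Let $W\subseteq W'$, let $T$ be $W'$-tame, let $T_0=K_{W'}(T)$, and let $A$ be a further list of at most $p$ vectors of $W'$, possibly empty. Then, modulo $W$, the short circuits of $T\cup A$ are exactly the circuits of $T_0\cup A$. In particular, $|K_W(T\cup A)|\le2p$.
\end{quote}
To see this, note that such a short circuit meets $T$ in a sublist with sum in $W'$. That sublist is a disjoint union of short circuits modulo $W'$, so it lies in $T_0$. Conversely, $|T_0\cup A|\le2p$.

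\medskip\noindent{\em Choice of $V$.}
Put
$$\Phi_W(T)=\min\{2P,\ |K_W(T)|+\eta_W(K_W(T))\}.$$
This is nondecreasing in $W$. Choose $V$ to maximize $\E\,\Phi_V(T)-\dim V/(100\ell)$. Comparison with the zero subspace gives $\dim V\le200P\ell\le p/2$.

For the rest of the proof we work in $\F^d/V$. Thus $V$ becomes the zero subspace, and we write $K(T)$ for $K_0(T)$. Subspaces of dimension at most $2p$ in the quotient have dimension at most $3p$ in $\F^d$, so the estimate on tameness applies to them. Let $\dim W'\le h$, where $1\le h\le2p$. Call $T$ {\em $(W',h)$-good} if it is $W'$-tame and $\Phi_{W'}(T)-\Phi_0(T)\le h/(10\ell)$. By the choice of $V$ and Markov's inequality, this has probability at least $0.9-o(1)$.

Suppose that $T$ is $(W',h)$-good, $T_0=K_{W'}(T)$ and $W\subseteq W'$. By $(*)$ we have $\Phi_W(T)=|K_W(T)|+\eta_W(T_0)$. Hence
\begin{equation}\label{eq:good}
|T_0|-|K_W(T)|\le\frac h{10\ell}\quad\mbox{and}\quad\eta_{W'}(T_0)-\eta_W(T_0)\le\frac h{10\ell}.
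\end{equation}

\medskip\noindent{\bf Claim 1.} {\em If $2\le j\le6\ell$, then $\lambda^jN_j(\mbox{\rm connected})\le4p$.}

Let $A$ be connected of size $j$, and let $R(T,A)$ say that $T$ is $(\spn A,j)$-good. Suppose this holds and put $T_0=K_{\spn A}(T)$. As $j/(10\ell)<1$, (\ref{eq:null}) and (\ref{eq:good}) give $\spn{T_0}\cap\spn A=0$. By $(*)$, $A$ is a component of $K(T\cup A)$, and this list has at most $2p$ members. So the counting principle applies with $q=2p$.

\medskip\noindent{\bf Claim 2.} {\em If $\dim W\le h\le p$, $1\le b\le p$ and $r\ge0$, then
$$\lambda^bN_b(\mbox{\rm cyclic of nullity at most $r$ modulo }W)\le2^{1+2b+h+2\ell r}.$$}
Let $B$ be such a list. Put $W'=W+\spn B$ and $\tau=(h+b)/(10\ell)$, and let $R(T,B)$ say that $T$ is $(W',h+b)$-good. Suppose this holds, and put
$$U=T\cup B,\quad T_0=K_{W'}(T),\quad K_1=K_W(T),\quad K_2=K_W(U).$$
By $(*)$, $K_1$ and $K_2$ are the unions of the circuits modulo $W$ of $T_0$ and of $T_0\cup B$, respectively. Thus $B\subseteq K_2\setminus K_1$. By (\ref{eq:good}), $|K_2\setminus K_1|\le b+\tau$ and
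$$\eta_W(K_2)-\eta_W(K_1)=\eta_W(B)+\eta_{W'}(T_0)-\eta_W(T_0)\le r+\tau .$$

We now count the possibilities for $B$ given $U$. The list $K_2$ is determined by $U$ and has at most $2p$ members. Working modulo $W$, extend a basis of $K_1$ to a basis $I$ of $K_2$. Then $I\cup K_1$ is obtained from $K_2$ by deleting at most $r+\tau$ members. It has the same nullity as the cyclic list $K_1$, so the union of its circuits is $K_1$. Hence there are at most $(2p+1)^{r+\tau}$ possibilities for $K_1$, and then at most $2^{b+\tau}$ for $B$. The counting principle applies with $q=2^b(4p+2)^{r+\tau}\le2^{b+2\ell r+(h+b)/5}$, which proves the claim.

\medskip\noindent{\bf Claim 3.} {\em With probability $1-o(1)$, every component of $K(T')$ has at most $6\ell$ members.}

By Claim 2 with $h=0$ and $r=1$, the expected number of circuits of $T'$ of size in $(3\ell,p]$ is at most $\sum_{b>3\ell}2^{1+2\ell-b}=o(1)$. By Claim 1, the expected number of connected sublists of $T'$ of size in $(3\ell,6\ell]$ is at most $\sum_{j>3\ell}4p\,8^{-j}=o(1)$. So with probability $1-o(1)$ there are none of either kind, and $|K(T')|\le P$. Suppose that a component then has more than $6\ell$ members, and fix one of them. The circuits through this member cover the component, and each has size at most $3\ell$. Adding them one at a time, we meet a connected sublist of size in $(3\ell,6\ell]$, a contradiction.

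\medskip\noindent{\bf Claim 4.} {\em Let $A$ be a fixed connected list of size $j$, where $\ell<j\le p$, and let $W=\spn A$. With probability at least $1/2$, $T'$ is $W$-tame and $A$ lies in a component of $K(T'\cup A)$ with at most $19\ell j$ members.}

Put $r=j/(10\ell)$. Consider sublists of $T'$ that have size in $(3j,p]$ and are cyclic of nullity at most $r$ modulo $W$. By Claim 2, their expected number is at most $\sum_{b>3j}2^{1+6j/5-b}=o(1)$. So with probability $0.9-o(1)$ there is no such sublist, the conclusion of Claim 3 holds, and $T$ is $(W,j)$-good. Assume all this. Put $T_1=K_W(T')\subseteq K_W(T)$. Then $|T_1|\le P$, and $\dim(\spn{T_1}\cap W)\le r$ by (\ref{eq:null}) and (\ref{eq:good}).

Let $I\subseteq T_1$ be a basis of $\spn{T_1}$, and let $B$ be the union of the circuits of $I$ modulo $W$. Then $\eta_W(B)=\eta_W(I)\le r$, so $|B|\le3j$. Each vector of $\spn{T_1}\cap W$ is the sum of a sublist of $I$. That sublist has zero sum modulo $W$, so it lies in $B$. Hence $\spn{T_1}\cap W\subseteq\spn B$.

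Let $E$ be the union of the components of $T_1$ that meet $B$. By $(*)$, each component of $T_1$ is a single member or a component of $K(T')$. Thus $|E|\le18\ell j$. Suppose that $y\in\spn{T_1\setminus E}$ can be written as $y=u+v$ with $u\in\spn E$ and $v\in W$. Then $v\in\spn{T_1}\cap W\subseteq\spn E$, so $y\in\spn E$ and hence $y=0$. Therefore the component of $T_1\cup A$ containing $A$ lies in $E\cup A$. By $(*)$ it is a component of $K(T'\cup A)$, and the claim follows.

\medskip
Finally, apply the counting principle to $T'$, with the event of Claim 4 as $R(T',A)$. Given $U=T'\cup A$, there are at most $2p$ possibilities for the component of $K(U)$, and then at most $\binom{19\ell j}{j}\le(52\ell)^j$ for $A$. As $4p\le4^j$, we obtain
$$N_j(\mbox{connected})\le(8/\lambda)^j\,4^j(52\ell)^j\le\ell^{-3j}.\qedhere$$
\end{proof}

To apply Theorem \ref{thm:conn} we need two lemmas. The first relies on the following results about nonempty sets $X\subseteq\F^n$ and numbers $\kappa\ge2$.
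\begin{itemize}
\item The Balog--Szemer\'edi--Gowers theorem \cite[Section 2.5]{TV}: if at least $|X|^3/\kappa$ quadruples in $X^4$ have zero sum, then some $X'\subseteq X$ satisfies $|X'|\ge\kappa^{-O(1)}|X|$ and $|X'+X'|\le\kappa^{O(1)}|X'|$.
\item The polynomial Freiman--Ruzsa theorem \cite{GGMT}: if $|X+X|\le\kappa|X|$, then $X$ is covered by at most $2\kappa^{12}$ cosets of a subspace of size at most $|X|$.
\end{itemize}

\begin{lemma}\label{lem:pfr}
There is an absolute constant $C$ with the following property. If $\phi:G\to\Z$ is nonzero and $\|\phi\|\le M$, then there is a subspace $H_0$ such that $Q(\phi)\le M^C|H_0|$ and $\phi$ is nonzero on at least an $M^{-C}$ fraction of some coset of $H_0$.
\end{lemma}
\begin{proof}
Let $X$ be the support of $\phi$. By Parseval's identity and H\"older's inequality,
$|X|/|G|\le\sum_x\hat\phi(x)^2\le M^{2/3}(\sum_x\hat\phi(x)^4)^{1/3}$. Also
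$$|G|^3\sum_x\hat\phi(x)^4=\sum_{s_1+s_2+s_3+s_4=0}\phi(s_1)\phi(s_2)\phi(s_3)\phi(s_4).$$
Since $|\phi|\le M$, at least $|X|^3/M^6$ quadruples in $X^4$ have zero sum. The two quoted theorems give a subspace $H_0$ with $|H_0|\le|X|$ and a coset of it containing at least $M^{-O(1)}|X|$ points of $X$. As $Q(\phi)\le M^2|X|$, both conclusions follow.
\end{proof}

\begin{lemma}\label{lem:newton}
Let $R>0$, and let $a_1,\ldots,a_\ell\in\mathbb{C}$ satisfy $|a_j|\le R^j$. Then there are $u_1,\ldots,u_\ell\in\mathbb{C}$ of modulus at most $2R$ with $\sum_iu_i^j=a_j$ for $1\le j\le\ell$.
\end{lemma}
\begin{proof}
Put $e_0=1$ and $je_j=\sum_{i=1}^j(-1)^{i-1}e_{j-i}a_i$. By Newton's identities, the roots of $\sum_{j=0}^\ell(-1)^je_ju^{\ell-j}$ have the required power sums. By induction $|e_j|\le R^j$, so for $|u|>2R$ the leading term is larger in modulus than the sum of the others.
\end{proof}

\begin{theorem}\label{thm:split}
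Let $\phi:G\to\Z$ be nonzero, and suppose that $|\hat\phi|\le\nu$ pointwise for some balanced $\nu$. Then $\phi$ has a $D$-part.
\end{theorem}

\begin{proof}
Take $H_0$ from Lemma \ref{lem:pfr} and let $d=\dim H_0$. If $d<10p\ell=20D\ell^7$, then $Q(\phi)\le2^{21D\ell^7}$, and $\phi$ is a $D$-part of itself with $H=0$. So assume that $d\ge10p\ell$.

Summing $\nu$ over cosets of $H_0^\perp$ gives a balanced function on $G/H_0^\perp\cong\F^d$, the dual of $H_0$. Apply Theorem \ref{thm:conn} to it. Let $V\supseteq H_0^\perp$ be the preimage in $G$ of the resulting subspace, and put $H=V^\perp$. Then $H$ has codimension at most $p/2$ in $H_0$. Hence $Q(\phi)\le2^p|H|$, and $\phi$ is nonzero on at least an $M^{-C}$ fraction of some coset $t_0+H$.

Let $f=\phi-\phi_H=\sum_{x\notin V}\hat\phi(x)\chi_x$. Expanding $f^j$ and using (\ref{eq:mom}), we get
\begin{equation}\label{eq:fmom}
(f^j)_H\le2D^j\quad\mbox{pointwise, for even $j$ with }2\le j\le3p .
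\end{equation}
For $\zeta\in\mathbb{C}$ define the $H$-invariant function
$$Z_\zeta=\big(e^{\zeta f}\,1_{\{|f|\le2D\}}\big)_H .$$
Since $\phi$ is integer-valued, $e^{2\pi\ii f}=e^{-2\pi\ii\phi_H}$, which is $H$-invariant. Therefore
\begin{equation}\label{eq:per}
Z_{\zeta+2\pi\ii}=e^{-2\pi\ii\phi_H}Z_\zeta .
\end{equation}

\medskip\noindent{\bf Claim.} {\em Let $\Lambda=\ell^3/8$ and $r\le3\ell$. If $\zeta_1,\ldots,\zeta_r\in\mathbb{C}$ satisfy $\sum_i|\zeta_i|\le\Lambda$ and $\sum_i\zeta_i^j=0$ for $2\le j\le\ell$, then $\|Z_{\zeta_1}\cdots Z_{\zeta_r}-1\|\le M^{-3}$.}

Let $s_1,\ldots,s_r$ be independent uniformly random elements of $H$. For $t\in G$ put $F=\sum_i\zeta_if(t+s_i)$ and $y=\max_i|f(t+s_i)|$. The product $\Pi=Z_{\zeta_1}\cdots Z_{\zeta_r}$ satisfies $\Pi(t)=\E\,[e^F1_{\{y\le2D\}}]$. We compare it with the $H$-invariant function $Y(t)=\sum_{j<p}\E F^j/j!$.

We first bound $\|\Pi-Y\|$. We have $|F|\le\Lambda y$. If $y\le2D$, then $(y/2D)^j\le(y/2D)^p$ for all $j\ge p$. If $y>2D$, the same holds for all $j<p$. In both cases
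$$\Big|e^F1_{\{y\le2D\}}-\sum_{j<p}F^j/j!\Big|\le e^{2D\Lambda}(y/2D)^p .$$
Hence $|\Pi-Y|\le re^{2D\Lambda}\rho$ pointwise, where $\rho=((f/2D)^p)_H$. By Cauchy--Schwarz and (\ref{eq:fmom}),
$$\rho^2\le((f/2D)^2)_H\cdot((f/2D)^{2p-2})_H\le2^{1-2p}(f^2)_H .$$
So $Q(\rho)\le2^{1-2p}Q(\phi)\le2^{1-p}|H|$. Since $p=2D\ell^6$, (\ref{eq:inv}) gives
$$\|\Pi-Y\|\le3\ell\,e^{2D\Lambda}\,2^{(1-p)/2}\le M^{-3}/2 .$$

Now we bound $\|Y-1\|$. For $x\notin V$ consider the random variable $\xi_x=\sum_i\zeta_i\chi_x(s_i)$. Then $F=\sum_{x\notin V}\hat\phi(x)\chi_x(t)\xi_x$. For a list $A$ of vectors outside $V$, put $\omega(A)=\E\prod_{x\in A}\xi_x$. Then $|\omega(A)|\le\Lambda^{|A|}$ and
$$\|Y-1\|\le\sum_{0<j<p}\frac1{j!}\sum_{A\in(G\setminus V)^j}\nu(A)\,|\omega(A)| .$$
As the $s_i$ are independent, the joint cumulant of $\xi_{x_1},\ldots,\xi_{x_j}$ is $\sum_i\zeta_i^j$ times the joint cumulant of $\chi_{x_1}(s_1),\ldots,\chi_{x_j}(s_1)$. It vanishes for $2\le j\le\ell$ by assumption, and for $j=1$ because $x_1\notin V$. Moments are sums of products of cumulants, so $\omega(A)=0$ whenever $1\le|A|\le\ell$.

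The spans of the components of $A$ modulo $V$ form a direct sum in $G/V$, the dual of $H$. So the families of variables $\xi_x$ belonging to different components are independent, and $\omega(A)$ is the product of the values of $\omega$ on the components. Thus $\omega(A)=0$ unless every component has more than $\ell$ members. Summing over the number $u$ of components and using Theorem \ref{thm:conn}, we obtain
\begin{align*}
\|Y-1\|&\le\sum_{u\ge1}\frac1{u!}\Big(\sum_{\ell<j<p}\Lambda^jN_j(\mbox{connected modulo }V)\Big)^u\\
&\le\exp(8^{-\ell}/7)-1\le M^{-3}/2 .
\end{align*}
This proves the claim.

\medskip\noindent{\em Construction of $\theta$.}
Let $B_j$ be the Bernoulli numbers, defined by $B_0=1$ and $\sum_{h<j}\binom jhB_h=0$ for $j\ge2$. By induction $|B_j|\le j!$. So Lemma \ref{lem:newton} gives $u_1,\ldots,u_\ell$ of modulus at most $2\ell$ with $\sum_iu_i^j=B_j$ for $1\le j\le\ell$. By the binomial theorem,
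\begin{equation}\label{eq:bern}
\sum_{i=1}^\ell\big((u_i+1)^j-u_i^j\big)=\ell-1\quad\mbox{for }2\le j\le\ell .
\end{equation}
Fix any $\zeta$ with $|\zeta|\le\ell^{3/2}$. Consider the $2\ell$ numbers consisting of $\zeta$, the numbers $2\pi\ii u_i$, and $\ell-1$ copies of $2\pi\ii$. For $j\ge2$, their $j$th power sum has modulus at most $\ell^{3j/2}+2\ell(13\ell)^j\le(20\ell^{3/2})^j$. By Lemma \ref{lem:newton} with $a_1=0$, we can append $\ell$ numbers of modulus at most $40\ell^{3/2}$ so that the power sums of orders $2,\ldots,\ell$ vanish.

Form a second sequence from this one by replacing each $2\pi\ii u_i$ with $2\pi\ii(u_i+1)$ and each of the $\ell-1$ copies of $2\pi\ii$ with 0. By (\ref{eq:bern}), its power sums of orders $2,\ldots,\ell$ vanish too. Both sequences have $3\ell$ terms, whose moduli add up to $O(\ell^{5/2})\le\Lambda$. So the corresponding products $\Pi$ and $\Pi'$ are both within $M^{-3}$ of 1 in spectral norm.

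In passing to the second sequence we added $2\pi\ii$ to $\ell$ terms and subtracted it from $\ell-1$ terms. By (\ref{eq:per}), $\Pi'=e^{-2\pi\ii\phi_H}\Pi$. The geometric series gives $\|\Pi^{-1}\|\le(1-M^{-3})^{-1}$, and therefore
$$\|e^{-2\pi\ii\phi_H}-1\|=\|(\Pi'-\Pi)\Pi^{-1}\|\le3M^{-3}.$$
The power series of the logarithm now gives an $H$-invariant function $g$ with $e^g=e^{-2\pi\ii\phi_H}$ and $\|g\|\le6M^{-3}$. Put $\theta=\phi_H+g/(2\pi\ii)$. Then $\theta$ is $H$-invariant and integer-valued, and $\|\theta-\phi_H\|\le M^{-3}$. It follows that $|\theta|\le2|\phi_H|$ pointwise, so $Q(\theta)\le4Q(\phi)\le2^{21D\ell^7}|H|$.

\medskip\noindent{\em The function $\theta$ is nonzero.}
Since $\Pi$ vanishes nowhere, we have also shown that $Z_\zeta(t_0)\ne0$ for all $|\zeta|\le\ell^{3/2}$. For an integer $a$, let $q_a$ be the fraction of points of $t_0+H$ at which $\phi=a$ and $|f|\le2D$. Put $q(v)=\sum_{|a|\le M}q_av^a$. Then $q(e^\zeta)=e^{\zeta\phi_H(t_0)}Z_\zeta(t_0)$. So $q$ has no zero with $\delta\le|v|\le1/\delta$, where $\delta=\exp(\pi-\ell^{3/2})$. We can therefore write
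$$q(v)=c\,v^{a_0}\prod_i(1-c_iv^{\pm1})$$
with at most $2M$ factors and all $|c_i|\le\delta$.

The coefficients of $\prod_i(1-c_iv^{\pm1})-1$ have moduli adding up to at most $(1+\delta)^{2M}-1\le3M\delta$. Since $q_{a_0}\le1$, we get $|c|\le2$ and $\sum_{a\ne a_0}q_a\le6M\delta$. By (\ref{eq:fmom}), $|f|>2D$ on at most a $2^{1-p}$ fraction of $t_0+H$. Hence $\phi=a_0$ on all but a fraction $\gamma\le6M\delta+2^{1-p}$ of $t_0+H$. For large $M$, this is smaller than any fixed negative power of $M$. In particular $\gamma<M^{-C}$, so $a_0\ne0$ by the choice of $t_0$. Then $|\phi_H(t_0)|\ge1-\gamma-M\gamma\ge1/2$, and so $\theta(t_0)\ne0$.
\end{proof}

Lemma \ref{lem:alg} requires a bound on $Q(\phi)$. We obtain it by another application of Theorem \ref{thm:split}.

\begin{lemma}\label{lem:pieces}
Every $\phi:G\to\Z$ with $\|\phi\|\le M-1$ is a sum of at most $M$ nonzero integer-valued functions $\phi_i$ such that $\sum_i\|\phi_i\|\le M$ and each $\phi_i$ is $H_i$-invariant for a subspace $H_i$ with
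$$Q(\phi_i)\le2^{42\|\phi_i\|\ell^7}|H_i| .$$
\end{lemma}
\begin{proof}
We may assume that $\phi\ne0$. Consider decompositions of $\phi$ into $t$ nonzero integer-valued functions with $\sum_i\|\phi_i\|\le\|\phi\|+2(t-1)M^{-2}$. One exists with $t=1$. Since each $\|\phi_i\|\ge1$, every such decomposition has $t\le M$, and hence $\sum_i\|\phi_i\|\le M$. Take one with $t$ maximum.

Fix $i$ and put $D=\lceil\|\phi_i\|\rceil\le2\|\phi_i\|$. For this $D$ the function $|\hat\phi_i|$ is trivially balanced, so $\phi_i$ has a $D$-part $\theta$. If $\theta\ne\phi_i$, then by Lemma \ref{lem:rules} we could replace $\phi_i$ by $\theta$ and $\phi_i-\theta$ and increase $t$. So $\phi_i=\theta$, which gives the required subspace.
\end{proof}

\begin{theorem}\label{thm:main}
Let $M\ge2$. If $\phi:\F^n\to\Z$ and $\|\phi\|\le M$, then $L(\phi)\le2^{O(\sqrt M\log^4M)}$.
\end{theorem}
\begin{proof}
Increasing $M$ by at most a constant, we may assume that it is a sufficiently large integer and that $\|\phi\|\le M-1$. Apply Lemma \ref{lem:pieces}. Each $\phi_i$ induces a function $\phi_i'$ on $G/H_i$ with the same spectral norm and with $Q(\phi_i')\le2^{42M\ell^7}\le2^{M^2/2}$. Blocks on $G/H_i$ pull back to blocks on $G$, so $L(\phi_i)\le L(\phi_i')$.

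Run Algorithm $\cal B$ on each $\phi_i'$ with $D=\lceil\sqrt M/\ell^3\rceil$. By Lemma \ref{lem:rules}, all unmarked functions have norm at most $M$. By Theorem \ref{thm:split}, Step 3 can therefore always be carried out. Lemma \ref{lem:alg} gives
$$L(\phi)\le M\cdot M^{2M/D+2}\cdot2^{21D\ell^7}=2^{O(\sqrt M\ell^4)}.\qedhere$$
\end{proof}

\begin{remark}
{\rm The exponent $1/2$ comes from balancing the costs of the two rules. To lower it, one would in particular have to show that integer-valued functions on $\F^n$ of spectral norm at most $n^2$ are sums of $2^{o(n)}$ blocks. Our argument does not give this.}
\end{remark}

We end this section by returning to equations. Call a system {\em reduced} if its left-hand sides are nonzero and distinct. Equations with the same left-hand side can be merged without changing the excess of any assignment \cite{CGJKR}. Given a reduced system and an integer $k$, define $\phi:\F^n\to\Z$ as follows. Put $\phi(0)=k$, put $\phi(s)=-(-1)^{b_s}w_s$ if the system has an equation $s\cdot z=b_s$ of weight $w_s$, and put $\phi(s)=0$ otherwise.

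\begin{proposition}\label{prop:lin}
The maximum excess is at most $k$ if and only if $\hat\phi\ge0$. In this case $\|\phi\|=k$.
\end{proposition}
\begin{proof}
The number $2^n\hat\phi(z)=\sum_s\phi(s)\chi_z(s)$ is $k$ minus the excess of $z$. If $\hat\phi\ge0$, then $\|\phi\|=\sum_z\hat\phi(z)=\phi(0)$.
\end{proof}

\section{Corollaries}\label{sec:cor}

We now apply the results of Section \ref{sec:norm} to \textsc{Max Lin}, to Boolean functions, and to sets of prescribed density.

\subsection{Structure of Systems with Small Maximum Excess}

A {\em block system} consists of the equations $s\cdot z=h(s)$ for $s\in B$, each of weight 1, where $B$ is an affine subspace of $\F^n$ and $h:B\to\F$ is affine. Two systems are {\em equivalent} if their excesses, as functions of the assignment, differ by a constant.

\begin{corollary}\label{cor:lin}
Let $k\ge2$. Every reduced system with integral weights and maximum excess at most $k$ is equivalent to a union of $2^{O(\sqrt k\log^4k)}$ block systems.
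\end{corollary}
\begin{proof}
Take $\phi$ from Proposition \ref{prop:lin} and decompose $-\phi$ into blocks by Theorem \ref{thm:main}. To a block $(-1)^b\chi_x1_B$ assign the block system $s\cdot z=x\cdot s+b$, $s\in B$. The excess of $z$ in the union of these systems is $-\sum_s\phi(s)\chi_z(s)$, which is the original excess minus $k$.
\end{proof}

When the weights are small, Rule \ref{rule:fold} is not needed and the bound becomes quasi-polynomial.

\begin{corollary}\label{cor:weights}
If the system in Corollary \ref{cor:lin} has all weights at most $w$, where $w$ is a positive integer, then it is equivalent to a union of $2^{O(w\log^7k)}$ block systems.
\end{corollary}
\begin{proof}
Take $\phi$ as before. Since $|\phi|\le\|\phi\|=k$, we may assume that $w\le k$. Let $M$ be the least integer that exceeds $k$ and is large enough for Section \ref{sec:norm}, and let $D=w+1$. The function $\nu=\hat\phi$ has sum $k$, and $|\sum_x\nu(x)\chi_x(s)|=|\phi(s)|\le w$ for $s\ne0$. So $\nu$ is balanced, and it remains so after adding any nonnegative function with sum at most 1.

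We apply Rule \ref{rule:split} repeatedly, maintaining $|\hat\phi|\le\nu$ for the current function $\phi$. As $\phi-\theta=(\phi-\phi_H)+(\phi_H-\theta)$, it suffices at each step to add $|\widehat{\phi_H-\theta}|$ to $\nu$. This function has sum at most $M^{-2}$, so $\nu$ stays balanced for $2k$ steps and Theorem \ref{thm:split} applies throughout. By Lemma \ref{lem:rules} we reach the zero function within $2k$ steps. Hence $L(\phi)\le2k\cdot2^{21D\ell^7}$, and we conclude as in Corollary \ref{cor:lin}.
\end{proof}

\subsection{Boolean Functions with Small Spectral Norm}

\begin{corollary}\label{cor:sub}
Let $M\ge2$. Every $\phi:\F^n\to\Z$ with $\|\phi\|\le M$ can be written as $\sum_{i=1}^L\pm1_{V_i}$, where the $V_i$ are linear subspaces and $L\le2^{O(\sqrt M\log^4M)}$.
\end{corollary}
\begin{proof}
A block is $1_{B_1}-1_{B_2}$ for two affine subspaces, one of which may be empty. If $a\notin H$, then $1_{a+H}=1_{H+\spn a}-1_H$. Now apply Theorem \ref{thm:main}.
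\end{proof}

\begin{corollary}
Let $M\ge2$ and $0<\varepsilon<1$, and let $\phi:\F^n\to\{0,1\}$ satisfy $\|\phi\|\le M$. Then there is a random polynomial over $\F$ of degree $O(\sqrt M\log^4M+\log(1/\varepsilon))$ that agrees with $\phi$ at each point with probability at least $1-\varepsilon$.
\end{corollary}
\begin{proof}
Reduce the sum in Corollary \ref{cor:sub} modulo 2. Following Razborov \cite{Raz}, replace each $1_{V_i}(s)$ by $\prod_{j=1}^u(1+x_j\cdot s)$, where the $x_j$ are independent and uniform in $V_i^\perp$. At a given point this changes the value with probability at most $2^{-u}$. Take $u=\lceil\log_2(L/\varepsilon)\rceil$.
\end{proof}

\subsection{Lower Bound on Spectral Norms of Sets of Given Density}

\begin{corollary}\label{cor:third}
Let $0<\varepsilon\le1/100$. If $X\subseteq\F^n$ has density within $\varepsilon$ of $1/3$, then
$$\|1_X\|=\Omega\left(\frac{\log(1/\varepsilon)}{(\log\log(1/\varepsilon))^7}\right).$$
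\end{corollary}
\begin{proof}
Apply Lemma \ref{lem:pieces} to $1_X$ with $M=\|1_X\|+O(1)$. The density $\mu$ of $X$ is $\sum_ia_i|H_i|/2^n$, where $a_i$ is the sum of the values of $\phi_i$ over a set of coset representatives of $H_i$. The $a_i$ are integers with $|a_i|\le2^{42\|\phi_i\|\ell^7}$. Writing them in binary expresses $\mu$ as a signed sum of $u\le43M\ell^7$ powers of 2. After merging or cancelling equal powers, we may assume that they are distinct.

For some $h\in\{0,2,\ldots,2u\}$, neither $2^{-h-1}$ nor $2^{-h-2}$ occurs in this sum. Then $2^h\mu$ is within $1/4$ of an integer, whereas $2^h/3$ is at distance $1/3$ from the integers. Hence $\varepsilon\ge4^{-u}/12$. Thus $M\ell^7=\Omega(\log(1/\varepsilon))$, and the result follows.
\end{proof}

In particular, if $|X|$ is the integer nearest to $2^n/3$, then $\|1_X\|=\Omega(n/\log^7n)$. This is tight up to the logarithmic factor, since a disjoint union of at most $n$ affine subspaces can have this size \cite{San07}.

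\begin{remark}
{\rm The proof in \cite{San19} produces $O(M)$ subspaces and uses $\exp(M^{3+o(1)})$ cosets of each. With that decomposition in place of Lemma \ref{lem:pieces}, the argument above gives only $\|1_X\|\ge(\log(1/\varepsilon))^{1/4-o(1)}$.}
\end{remark}

\begin{thebibliography}{99}

\bibitem{Aiz} M. Aizenman, Geometric analysis of $\varphi^4$ fields and Ising models. Comm. Math. Phys. 86 (1982), 1--48.

\bibitem{ALWZ} R. Alweiss, S. Lovett, K. Wu and J. Zhang, Improved bounds for the sunflower lemma. Ann. of Math. 194 (2021), 795--815.

\bibitem{Cohen} P.J. Cohen, On a conjecture of Littlewood and idempotent measures. Amer. J. Math. 82 (1960), 191--212.

\bibitem{CFG} R. Crowston, M. Fellows, G. Gutin, M. Jones, F. Rosamond, S. Thomass\'e and A. Yeo, Simultaneously satisfying linear equations over $\F$: MaxLin2 and Max-$r$-Lin2 parameterized above average. Proc. FSTTCS 2011; arXiv:1104.1135.

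\bibitem{CGJKR} R. Crowston, G. Gutin, M. Jones, E.J. Kim and I.Z. Ruzsa, Systems of linear equations over $\F$ and problems parameterized above average. Proc. SWAT 2010, 164--175; arXiv:1002.0286.

\bibitem{GGMT} W.T. Gowers, B. Green, F. Manners and T. Tao, On a conjecture of Marton. Ann. of Math. 201 (2025), 515--549.

\bibitem{GS} B. Green and T. Sanders, Boolean functions with small spectral norm. Geom. Funct. Anal. 18 (2008), 144--162.

\bibitem{JMTZ} Z. Jin, A. Milojevi\'c, I. Tomon and S. Zhang, From small eigenvalues to large cuts, and Chowla's cosine problem. arXiv:2509.03490.

\bibitem{LP} G. Last and M. Penrose, {\em Lectures on the Poisson Process}. Cambridge University Press, 2017.

\bibitem{MRS} M. Mahajan, V. Raman and S. Sikdar, Parameterizing above or below guaranteed values. J. Comput. Syst. Sci. 75 (2009), 137--153.

\bibitem{Oxley} J. Oxley, {\em Matroid Theory}, 2nd edition. Oxford University Press, 2011.

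\bibitem{Raz} A.A. Razborov, Lower bounds on the size of bounded depth circuits over a complete basis with logical addition. Math. Notes 41 (1987), 333--338.

\bibitem{San07} T. Sanders, The $\ell^1$-norm of the Fourier transform on compact vector spaces. Bull. London Math. Soc. 39 (2007); arXiv:math/0605519.

\bibitem{San10} T. Sanders, Chowla's cosine problem. Israel J. Math. 179 (2010), 1--28.

\bibitem{San19} T. Sanders, Boolean functions with small spectral norm, revisited. Math. Proc. Cambridge Philos. Soc. 167 (2019); arXiv:1804.04050.

\bibitem{STV} A. Shpilka, A. Tal and B.L. Volk, On the structure of Boolean functions with small spectral norm. Proc. ITCS 2014, 37--48.

\bibitem{TV} T. Tao and V.H. Vu, {\em Additive Combinatorics}. Cambridge University Press, 2006.

\bibitem{TWXZ} H.Y. Tsang, C.H. Wong, N. Xie and S. Zhang, Fourier sparsity, spectral norm, and the log-rank conjecture. Proc. FOCS 2013, 658--667.

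\bibitem{YL} C.N. Yang and T.D. Lee, Statistical theory of equations of state and phase transitions. I. Theory of condensation. Phys. Rev. 87 (1952), 404--409.

\end{thebibliography}

\end{document}
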